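\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\vf}{\varphi}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\PD}{\operatorname{PD}}
\newcommand{\CZ}{\operatorname{CZ}}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\Spinc}{\mathrm{Spin}^c}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Def}[Thm]{\textbf{Definition}}
\newtheorem{Rmk}[Thm]{\textbf{Remark}}
\numberwithin{equation}{section}

\title[The knot Floer filtration and periodic Floer homology]{The knot Floer filtration of fibred links and periodic Floer homology of the monodromy}
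\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Heegaard Floer complex filtered by a fibred knot is filtered chain homotopy equivalent to the periodic Floer complex of the monodromy. The equivalence respects $\Spinc$ structures and relative homological gradings, and it extends to fibred links.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A null-homologous knot $K$ in a closed oriented three-manifold $Y$ filters the Heegaard Floer complex $\widehat{CF}(Y)$, and knot Floer homology is the homology of the associated graded complex \cite{OSknot,Ra}. The filtered complex carries more information than these groups. For example, it determines the $\F[U]$-module $HFK^-$ and the concordance invariant $\tau$. Throughout the paper the coefficients are in $\F=\Z/2\Z$, and a bar denotes reversal of orientation.

If $K$ is fibred, with genus $g$ and monodromy $\vf$, there is a second filtered complex, defined by dynamics. This is the periodic Floer complex $PFC_{2g}(T_\vf)$, whose generators are collections of periodic orbits of $\vf$ of total period $2g$. The boundary of the mapping torus $T_\vf$ contains an elliptic orbit $e$, and the Alexander degree of a generator is $g$ minus the multiplicity of $e$. The graded piece of Alexander degree $d-g$ has homology $PFH^\sharp_d(T_\vf)$. For $d=1$ this is the fixed point Floer homology $HF^\sharp(\vf)$. Ghiggini and Spano \cite{GS} proved that
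\begin{equation}\label{eq:known}
\widehat{HFK}(\overline Y,\overline K;d-g)\cong PFH^\sharp_d(T_\vf)
\end{equation}
for $d=1$, and Ni \cite{Ni} obtained a closely related result. Colin, Ghiggini and Honda \cite{CGHsut} then proved \eqref{eq:known} for every $d$.

These are isomorphisms of vector spaces, one for each $d$. They do not compare the Maslov grading with the ECH index, nor the differentials which lower the Alexander degree. A comparison that takes those differentials into account was conjectured, for embedded contact homology, by Spano \cite{Sp} and studied by Brown \cite{Br}. We compare the two filtered complexes themselves. Let $\xi$ be the contact structure supported by the open book, and put $\s_a=\s_\xi+\PD(a)$ for $a\in H_1(Y)$.

\begin{Thm}\label{thm:main}
Let $K\subset Y$ be a fibred knot of genus $g\ge1$ with monodromy $\vf$. For every $a\in H_1(Y)$ there is a filtered chain homotopy equivalence
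\[
\widehat{CF}(\overline Y,\s_a)\simeq PFC_{2g}(T_\vf,a),
\]
where the left side is filtered by $\overline K$ and the right side by the Alexander degree. It takes the relative Maslov grading to the ECH index.

The same holds for a fibred link, if on the left the link is replaced by its knotification and on the right the elliptic orbits on the different boundary tori are identified.
\end{Thm}

The periodic Floer complex is taken with the standard Morse--Bott model at the boundary, described in Section~\ref{ss:standard}. The precise statement for links is Theorem~\ref{thm:links}. Passing to associated graded complexes gives \eqref{eq:known}, now with homological gradings and for links.

The proof has two parts. In the first we cap the page with a surface of very large genus which has no orbits of small period. The Floer homologies of the resulting closed mapping torus agree, by theorems of Lee--Taubes and Kutluhan--Lee--Taubes. We show that each of them is the homology of one filtration level of the corresponding complex. The cap is a cabled knot in $S^1\times S^2$ with non-torsion $\Spinc$ structure. This device is taken from Ni \cite{Ni} and Baldwin--Ni--Sivek \cite{BNS}, who used it in degree one, following the strategy of Baldwin--Hu--Sivek \cite{BHS}.

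The homology of the filtration levels does not determine a filtered complex: one also needs the ranks of the maps between levels. The second part of the proof finds these ranks inside a single group. We add $k$ handles to the page and extend the monodromy by the identity. In both theories, the loops in the new handles act through the inclusion of one filtration level in the next. The isomorphisms for closed manifolds respect the action of loops, and by letting $k$ vary we recover every rank.

Section~\ref{s:app} contains the proofs of the following consequences, in which $K$ is a fibred knot. The first is the periodic Floer counterpart of Spano's conjecture.

\begin{Cor}\label{cor:minus}
There are isomorphisms $PFH_d(T_\vf)\cong HFK^-(\overline Y,\overline K;g-d)$, for $d\geq 0$, under which multiplication by $e$ corresponds to $U$. The invariant $b$ of Baldwin and Vela-Vick \cite{BVV} is the least $d$ for which $e^d$ is a boundary. If $Y=S^3$, then
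\[
\tau(K)=g-\min\{d \mid e^{2g-d}\colon PFH_d(T_\vf)\to PFH_{2g}(T_\vf)\text{ is nonzero}\}.
\]
\end{Cor}

\begin{Cor}\label{cor:Phi}
The open-closed map $\Phi$ of \cite{CGHeq,GS} from $\widehat{CF}(\overline Y)$ to $PFC_{2g}(T_\vf)$ identifies the filtrations induced on homology. It is chain homotopic to a filtered chain homotopy equivalence.
\end{Cor}

The gradings constrain the way in which periodic orbits are embedded in $Y$.

\begin{Cor}\label{cor:alt}
Let $K\subset S^3$ be a hyperbolic fibred alternating knot, and let $\gamma$ be the orbit through a nonsingular interior fixed point of its pseudo-Anosov monodromy. Then
\[
\CZ(\gamma)=\slk(\gamma)+1,
\]
where $\CZ$ is the Conley--Zehnder index in the Seifert framing of $\gamma$, and $\slk$ is the self-linking number of $\gamma$ as a braid in the open book.
\end{Cor}

The equivalence in Theorem~\ref{thm:main} is not canonical, and the homotopy in Corollary~\ref{cor:Phi} is not shown to be filtered. Thus we do not prove that $\Phi$ itself induces \eqref{eq:known}, as \cite{GS} does for $d=1$. We also do not treat the doubly filtered complex $CFK^\infty$, or knots which are not fibred.

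A different relation between Heegaard Floer homology and periodic orbits, through veering branched surfaces, has been developed by Alfieri and Tsang \cite{AT}.

\section{Preliminaries}

\subsection{Open book decompositions}\label{ss:ob}
Let $(K,S,\vf)$ be an open book decomposition of a closed, connected, oriented three-manifold $Y$, whose binding has $n$ components. The exterior of $K$ is
\[
T_\vf=(\R\times S)/\big((t+1,x)\sim(t,\vf(x))\big).
\]
On $T_\vf$, the $\Spinc$ structure $\s_\xi$ is that of the plane field tangent to the pages. For $a\in H_1(Y)$, let $\delta(a)\ge0$ be the generator of $\langle c_1(\s_a),H_2(Y)\rangle\subset2\Z$.

Let $P^-$ be a sphere with $n+1$ holes, and let $P_k^+$ be a surface of genus $k$ with two boundary circles. Form the surfaces
\[
S_0=S\cup P^-,\qquad S_k=S_0\cup P_k^+,
\]
each with connected boundary, and extend $\vf$ over them by the identity. This gives open books with bindings $K_k\subset Y_k$. The knot $K_0\subset Y_0=Y\#^{n-1}(S^1\times S^2)$ is the knotification of $K$ \cite[Section 2]{OSknot}. It equals $K$ when $n=1$. Moreover
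\[
(Y_k,K_k)=(Y_0,K_0)\,\#\,\big(\#^{2k}(S^1\times S^2),B_k\big),
\]
where $B_k$ is the Borromean knot, the fibred knot of genus $k$ with trivial monodromy. Fix loops $\zeta_1,\dots,\zeta_{2k}\subset P_k^+$ which form a basis for the first homology of the page of $B_k$.

We regard $H_1(Y_0)$ as a summand of $H_1(Y_k)$. For $a\in H_1(Y_0)$, the structure $\s_a$ on $Y_k$ is torsion on the new summands, so $\delta(a)$ does not depend on $k$. From now on $g$ is the genus of $S_0$, and we fix an integer
\[
D\ge\max\{2g,1\}.
\]

\subsection{Knot Floer homology}\label{ss:hfk}
In this subsection $K'\subset Y'$ is any fibred knot, of genus $g'$. The complex $\sC=CFK^\infty(\overline{Y'},\overline{K'},\s)$ is generated by triples $[\mathbf x,i,j]$, where $j-i$ is the Alexander degree of $\mathbf x$. We identify $\Spinc$ structures on $Y'$ and $\overline{Y'}$ by means of oriented plane fields, and we compute Alexander degrees with the page. Then $\widehat{HFK}(\overline{Y'},\overline{K'};-g')\cong\F$ lies in $\s_\xi$ \cite{OScontact}. The opposite convention only conjugates the $\Spinc$ labels. For $\s=\s_a$ we put
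\[
\cC(K',a)=\sC\{i=0\},\qquad F_d\,\cC(K',a)=\sC\{i=0,\ j\le d-g'\}.
\]
This filtered complex is relatively $\Z/\delta(a)$-graded.

Up to filtered homotopy equivalence, we may take $\sC$ to be \emph{reduced}: the $\mathbf x$ run over a basis of $\widehat{HFK}$, and each term of the differential strictly lowers $i+j$. For non-torsion $\s$ this may require completing with respect to $U$, which does not affect the subquotients used below. In a reduced model $F_{-1}=0$ and $F_{2g'}$ is the whole complex.

A loop $\zeta$ in the knot exterior acts on $\sC$ by a filtered chain map $A_\zeta$ of degree $-1$. Maps which count holomorphic triangles commute with $A_\zeta$ up to homotopy when $\zeta$ is carried across the cobordism \cite[Section 2]{OStri}. The homotopy counts the same triangles with weights, so it is filtered whenever the map is. This applies to the K\"unneth equivalence \cite[Theorem 7.1]{OSknot}, which identifies the complex of a connected sum with the tensor product over $\F[U,U^{-1}]$ of the complexes of the summands. A loop in one summand acts on the corresponding factor.

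By \cite[Section 9]{OSknot}, $\cC(B_k,0)$ is equivalent to $\Lambda^*\F^{2k}$ with zero differential. The summand $\Lambda^m$ has filtration level $m$ and relative degree $m$, and $A_{\zeta_l}$ is the contraction $\iota_l$ with the $l$-th coordinate.

The next lemma is the argument of \cite[Section 4]{Ni}, with gradings and loops kept track of.

\begin{Lemma}\label{lem:zero}
Suppose that $HF^+(\overline{Y'},\s)=0$. Let $M$ be the zero surgery on $K'$, with fibre $\Sigma$. Let $\mathfrak t$ be the $\Spinc$ structure on $M$ which agrees with $\s$ on the knot exterior and satisfies $\langle c_1(\mathfrak t),[\Sigma]\rangle=2m$. Then
\[
HF^+(\overline M,\mathfrak t)\cong H_*(\sC\{i\ge0,\ j<m\}).
\]
The isomorphism commutes with the $A_\zeta$ and preserves relative gradings modulo the divisibility of $c_1(\mathfrak t)$.
\end{Lemma}

\begin{proof}
Consider the exact triangle relating $\overline{Y'}$, $\overline M$ and a large positive surgery on $\overline{K'}$ \cite[Section 9]{OSprop}, \cite[Theorem 3.1]{OSint}. The first term vanishes in $\s$. By the adjunction inequality, $\mathfrak t$ is the only $\Spinc$ structure in its class modulo the surgery coefficient which can contribute to the second term. So $HF^+(\overline M,\mathfrak t)$ is isomorphic to the corresponding group of the large surgery. By \cite[Theorem 4.4]{OSknot}, that group is $H_*(\sC\{i\ge0\text{ or }j\ge m\})$. The quotient of this complex by $\sC\{i\ge0,j<m\}$ is $\sC\{j\ge m\}$, which computes $HF^+(\overline{Y'},\s)=0$.

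The maps used are triangle maps and an inclusion, so they commute with $A_\zeta$. Each triangle map involves a single $\Spinc$ structure, and is therefore homogeneous. For the large surgery map this holds by definition. For the other map, the cobordism is homotopy equivalent to the union of the two surgeries along the knot exterior. Since $H^1(M)$ surjects onto the first cohomology of the exterior, the Mayer--Vietoris sequence shows that a $\Spinc$ structure on the cobordism is determined by its restrictions to the two surgeries.
\end{proof}

\subsection{Periodic Floer homology}\label{ss:pfh}
We follow \cite{Hu1,HS} and \cite[Section 3 of Part I]{CGHeq}. Let $X$ be a compact oriented three-manifold with a fibration $t\colon X\to\R/\Z$, and let $V$ be the plane field tangent to the fibres. Let $\omega$ be a closed two-form which is positive on $V$, and define $R$ by $\iota_R\omega=0$ and $dt(R)=1$. A closed orbit of $R$ is \emph{short} if its period is at most $D$. We assume that all short orbits, simple or not, are nondegenerate.

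An orbit set is a monomial in the simple orbits in which hyperbolic orbits have exponent at most one. Its degree is its total period. Let $J$ be an $\R$-invariant almost complex structure on $\R\times X$ with $J\partial_s=R$, which preserves $V$ and is compatible with $\omega|_V$. The \emph{energy} of a holomorphic curve is the integral of $\omega$, and the integrand is nonnegative. We call $J$ \emph{regular} if all somewhere injective curves of degree at most $D$ are cut out transversely. In that case a holomorphic current of ECH index $I=1$ consists of one embedded curve of Fredholm index one and some trivial cylinders.

For $d\le D$, the complex $PFC_d(X)$ is generated by the orbit sets of degree $d$, and its differential counts currents with $I=1$ modulo translation. For a loop $\zeta$ disjoint from the short orbits, $A_\zeta$ counts the same currents, weighted by their intersection numbers with $\R\times\zeta$. If $Z,Z'$ are relative homology classes between the same two orbit sets of class $\Gamma\in H_1(X)$, then
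\begin{equation}\label{eq:amb}
I(Z)-I(Z')=\langle c_\Gamma,Z-Z'\rangle,\qquad c_\Gamma=c_1(V)+2\PD(\Gamma).
\end{equation}
Suppose that $X$ is the exterior of a fibred knot in $Y'$. Then $\Gamma$ is determined by its degree and its image $a\in H_1(Y')$, and $c_\Gamma$ is the restriction of $c_1(\s_a)$. So the summand $PFC_d(X,a)$ is relatively $\Z/\delta(a)$-graded.

A \emph{neck} is a region $\cN=[y_0,y_1]\times(\R/2\pi\Z)\times(\R/\Z)\subset X$, with coordinates $(y,\vartheta,t)$, on which
\[
\omega=dy\wedge(d\vartheta+H'(y)\,dt),\qquad 0<H'<2\pi/D.
\]
Here $R=\partial_t-H'\partial_\vartheta$, so a neck contains no short orbit. Its \emph{area} is $2\pi(y_1-y_0)$. The following is a form of the blocking lemma of \cite{CGHob}.

\begin{Lemma}\label{lem:neck}
Let $\cN$ be a separating neck with no short orbit on one of its sides. Let $C$ be a holomorphic curve of finite energy and degree at most $D$ in the interior of $\R\times X$. If the energy of $C$ is less than the area of $\cN$, or if $\cN$ is a collar of a boundary component, then $C$ misses $\R\times\operatorname{int}\cN$.
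\end{Lemma}

\begin{proof}
The slices $C\cap\{y=\text{const}\}$ all represent one class $\sigma\in H_1(T^2)$. Since $C$ has no ends on one side of $\cN$, Stokes' theorem gives $\langle dt,\sigma\rangle=0$. Hence the energy of $C$ in $\cN$ is $(y_1-y_0)\langle d\vartheta,\sigma\rangle$, an integer multiple of the area. Under either hypothesis it vanishes; in the second case, because $\sigma=0$. A component of $C$ meeting the interior of $\cN$ would then be a trivial cylinder over a short orbit in $\cN$, and there is none.
\end{proof}

When $X$ has boundary, $\omega$ will be exact and each boundary component will have a neck as a collar. In these collars $\vartheta$ parametrises the oriented boundary of the fibre, and the $t$-circles are meridians of the binding. For closed manifolds we use the following theorem.

\begin{Thm}[\cite{LT,KM,KLT}]\label{thm:closed}
Let $M$ be closed, with connected fibres of genus $G$, and suppose that all closed orbits are nondegenerate. Let $\Gamma\in H_1(M)$ have degree less than $G-1$, and suppose that $[\omega]=-\rho\,c_\Gamma$ for some $\rho>0$. Then, for generic $J$,
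\[
PFH(M,\Gamma)\cong HF^+(\overline M,\s_V+\PD(\Gamma))
\]
as relatively graded modules over $\Lambda^*(H_1(M)/\mathrm{Tors})$.
\end{Thm}

Here $J$ is generic among the $\R$-invariant structures which are tamed by $ds\wedge dt+\omega$, send $\partial_s$ to $R$, and preserve $V$ along the orbits that occur in generators. The theorem is a composition of three isomorphisms, which we use with coefficients in $\F$. Lee and Taubes \cite[Theorem 1.1 and Section 6]{LT} identify the left side with monopole Floer cohomology for a positively monotone perturbation. Continuation maps and duality \cite[Section 31]{KM} identify that group with the balanced monopole Floer homology of $\overline M$. The Main Theorem of \cite{KLT} then gives $HF^+$.

\begin{Rmk}\label{rmk:flux}
The Poincar\'e dual of a loop in a fibre is represented by a closed two-form which is supported near the loop and vanishes on $V$. Adding any multiple of it to $\omega$ keeps $\omega$ positive on $V$. In an open book the loops in a page generate $H_1(Y)$, so every class restricted from $H^2(Y;\R)$ is represented by a combination of such forms.
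\end{Rmk}

\subsection{The standard model at the boundary}\label{ss:standard}
Return to the open book $(K,S,\vf)$, and enlarge $S$ by a collar. Near each boundary component take coordinates $(y,\vartheta)\in[1,4]\times\R/2\pi\Z$, with $\partial S=\{y=2\}$. Let $X\supset T_\vf$ be the enlarged mapping torus. On each collar we require
\[
\omega=dy\wedge d\vartheta+dH\wedge dt,\qquad H=H_0(y)+\epsilon\,\beta(y)\cos\vartheta .
\]
Here $H_0'$ has the sign of $y-2$, $H_0''(2)>0$ and $|H_0'|<2\pi/D$. The function $\beta$ is supported in $(1,3)$ and equals $1$ near $2$. For small $\epsilon>0$, the only simple short orbits in the $i$-th collar are an elliptic orbit $e_i$ over the minimum of $H$ and a hyperbolic orbit $h_i$ over its saddle. Both lie in $\partial T_\vf$.

We also require $\omega$ to have a primitive which equals $H\,dt+(y+c_i)\,d\vartheta$ on the $i$-th collar, for some constants $c_i$. This zero flux condition can be arranged by Remark~\ref{rmk:flux}, and for a knot it just says that $\omega$ is exact. Finally, $J$ is regular and satisfies $J\partial_y=\partial_\vartheta$ on a neighbourhood of $\{y\ge2\}$. We check below that such $J$ exist.

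For a knot this is the Morse--Bott perturbation used in \cite[Section 2]{GS}, and we write $e=e_1$ and $PFC_d(T_\vf)=PFC_d(X)$.

\section{Adding handles to the page}

In this section we compute the periodic Floer homology of $K_k$, with the action of the loops $\zeta_l$, from the filtered complex of $K$.

\subsection{Holomorphic curves outside the mapping torus}
The exterior of $K_k$ is $X_k=X\cup\big(S^1\times(P^-\cup P_k^+)\big)$. We extend the data of Section~\ref{ss:standard} to $X_k$.

First prolong the collars by necks in which $H'$ decreases to a very small positive value. Then extend the area form over $P^-\cup P_k^+$, and extend $H$ as a Morse function with very small first and second derivatives, so that $\partial X_k$ has a neck as a collar. We choose the extension to have only saddles: $u_1,\dots,u_{n-1}$ in $P^-$ and, at higher values, $v_1,\dots,v_{2k}$ in $P^+_k$. Let $\omega$ be the area form plus $dH\wedge dt$. It is exact, because the primitive of Section~\ref{ss:standard} extends. The only new simple short orbits lie over the saddles, and we denote them by the same letters.

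Extend $J$ so that it is independent of $t$ and no gradient line of $H$ joins two saddles. Each circle $\{y=2\}$ is a union of gradient lines. Hence both lines descending from any saddle end at minima $e_i$.

A map $(s,t)\mapsto(s,t,\ell(s))$ is holomorphic exactly when $\ell'=\nabla H$. We call the orbits over critical points of $H$ \emph{Morse orbits}. A \emph{Morse cylinder} is either a trivial cylinder over a Morse orbit, or the cylinder over a gradient line between a saddle and a minimum. The latter has its positive end at the saddle.

We use the product trivialisation along Morse orbits. For $m\le D$,
\begin{equation}\label{eq:cz}
\CZ(e_i^m)=-1,\qquad \CZ(h^m)=0\quad\text{for every saddle }h.
\end{equation}
A Morse cylinder $Z$ can be pushed off the Morse orbits in a constant direction and then slid into $\R\times\partial X_k$, while its ends avoid all short orbits. So its relative intersection number with any relative class $C$ vanishes:
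\begin{equation}\label{eq:Q}
Q(C,Z)=0.
\end{equation}
Together with \eqref{eq:cz}, this gives, in total degree at most $D$,
\begin{equation}\label{eq:add}
I(C+Z)=I(C)+I(Z),\qquad
I(Z)=\begin{cases}0&\text{if $Z$ is trivial,}\\ 1&\text{otherwise.}\end{cases}
\end{equation}

The next lemma is a version of the trapping lemma of \cite{CGHob}. Its proof does not use regularity of $J$.

\begin{Lemma}\label{lem:trap}
Let $C\subset\R\times X_k$ be a connected somewhere injective holomorphic curve of degree at most $D$ which is not a Morse cylinder. Then $C$ has no positive end at a Morse orbit, and it is contained in $\R\times\operatorname{int}T_\vf$.
\end{Lemma}

\begin{proof}
Let $Z$ be a Morse cylinder. Suppose that $C$ and $Z$ have ends of the same sign at the same orbit, where the end of $C$ may be a multiple one. By \cite{Si}, their difference is asymptotic to $\exp(\lambda s)\psi(t)$ for an eigenfunction $\psi$ of the asymptotic operator. Let $w$ be the winding number of $\psi$. By \eqref{eq:cz} and \cite{HWZ},
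\begin{itemize}
\item $w\ge0$ at a negative end;
\item $w\le0$ at a positive end at a saddle;
\item $w\le-1$ at a positive end at a minimum.
\end{itemize}
Positivity of intersections gives
\[
0\le\#(C\cap Z)=Q(C,Z)+\sum_{\text{positive ends}}w-\sum_{\text{negative ends}}w .
\]
By \eqref{eq:Q}, $C$ is disjoint from $Z$ and every $w$ is zero. Taking $Z=\R\times e_i$, we see that $C$ has no positive end at $e_i$.

Suppose that $C$ has a positive end at a saddle $h$. Taking $Z=\R\times h$, we see that its leading eigenfunction has winding number zero. The decaying eigenfunctions of winding number zero are the constant vectors in the descending direction of $H$. So a suitable translate $Z'$ of one of the two gradient cylinders below $h$ has the same leading term as this end. The difference of the two ends then decays faster, and so has $w<0$. This contradicts the previous paragraph applied to $Z'$.

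Since $\omega$ is exact, $C$ is not closed, and so it has a positive end. That end is at an orbit in the interior of $T_\vf$. The hypersurface $\R\times\partial T_\vf$ is a union of Morse cylinders, so $C$ does not meet it.
\end{proof}

In particular, every such $C$ enters the region where $J$ is unconstrained, and so it is regular for generic $J$ \cite[Lemma 9.12]{Hu1}. Gradient cylinders are automatically regular \cite{We}. Thus regular $J$ as in Section~\ref{ss:standard} exist, and their extensions to $X_k$ are regular.

\subsection{The Alexander filtration}
Write an orbit set in $X_k$ as $\gamma\mu$, where $\gamma$ consists of orbits in the interior of $T_\vf$ and $\mu$ of Morse orbits. By Lemma~\ref{lem:trap}, the nontrivial component of a current with $I=1$ either is a gradient cylinder, or lies over the interior of $T_\vf$ and has its positive ends in $\gamma$. By \eqref{eq:add}, it follows that
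\begin{equation}\label{eq:leibniz}
\partial(\gamma\mu)=(\partial\gamma)\mu+\gamma\,\partial\mu ,
\end{equation}
where squares of hyperbolic orbits are set to zero. The term $\partial\gamma$ involves only orbits in $T_\vf$, and does not depend on $k$. On monomials in the Morse orbits, $\partial$ is the derivation with $\partial e_i=0$ and $\partial h=e_i+e_j$, where $e_i,e_j$ are the ends of the arc descending from the saddle $h$. In particular $\partial h_i=0$.

\begin{Def}
Let $\cP$ be the quotient of $PFC_D(X)$ in which $e_1,\dots,e_n$ are identified with one variable $e$. Let $F_d\cP$ be spanned by the generators divisible by $e^{D-d}$. For $a\in H_1(Y_0)$, let $\cP(a)$ be the summand spanned by the orbit sets of class $a$.
\end{Def}

By \eqref{eq:leibniz}, each $F_d\cP$ is a subcomplex. We give $\cP(a)$ the relative $\Z/\delta(a)$-grading defined by the ECH index in $X_0$. To see that it is well defined, note that the arcs descending from $u_1,\dots,u_{n-1}$ form a tree with vertices $e_1,\dots,e_n$, because $P^-$ is connected. By \eqref{eq:add}, replacing one $e_i$ by another therefore preserves the index.

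For a knot, $F_d\cP\cong PFC_d(T_\vf)$, and the inclusion $F_d\cP\subset F_{d+1}\cP$ is multiplication by $e$. If also $D=2g$, then $F_d\cP$ is the part of $PFC_{2g}(T_\vf)$ of Alexander degree at most $d-g$.

\subsection{The action of the new loops}
For a graded filtered complex $\cB$, define
\[
\cM_k(\cB)=\bigoplus_{m=0}^D\Lambda^m\F^{2k}\otimes H_*(F_{D-m}\cB),
\]
with $\Lambda^m$ in degree $m$. Let $\zeta_l$ act on it by the tensor product of the contraction $\iota_l$ with the map $H_*(F_{D-m}\cB)\to H_*(F_{D-m+1}\cB)$.

\begin{Prop}\label{prop:handles}
For every $a\in H_1(Y_0)$ and $k\ge0$ there are isomorphisms
\[
PFH_D(X_k,a)\cong\cM_k(\cP(a)),\qquad H_*(F_D\,\cC(K_k,a))\cong\cM_k(\cC(K_0,a))
\]
which preserve relative gradings and the actions of $\zeta_1,\dots,\zeta_{2k}$.
\end{Prop}

\begin{proof}
The second isomorphism follows from the K\"unneth formula and the description of $\cC(B_k,0)$ in Section~\ref{ss:hfk}.

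For the first, let $\Lambda$ be the exterior algebra on $v_1,\dots,v_{2k}$, with zero differential and with each $v_l$ of filtration level one and degree one. Define
\[
\pi\colon PFC_D(X_k,a)\longrightarrow F_D\big(\Lambda\otimes\cP(a)\big)
\]
as follows. A generator containing some $u_j$ goes to zero. A generator $v_{l_1}\cdots v_{l_m}\alpha$, with $\alpha$ in $T_\vf$, goes to $v_{l_1}\cdots v_{l_m}\otimes e^m\alpha$. By \eqref{eq:leibniz} this is a chain map, and by \eqref{eq:add} it preserves relative gradings.

Filter the source by the total degree of the factors other than the $e_i$ and $u_j$. Its graded piece at level $d$ is the graded piece of the target at level $d$, tensored with the degree $D-d$ part of the Koszul complex
\[
\F[e_1,\dots,e_n]\otimes\Lambda(u_1,\dots,u_{n-1}).
\]
The linear forms $\partial u_j$ correspond to the edges of a spanning tree, so they are independent. Hence the Koszul complex has homology $\F[e]$. Thus $\pi$ is a quasi-isomorphism on graded pieces, and so it is a quasi-isomorphism. The homology of its target is $\cM_k(\cP(a))$.

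By Lemma~\ref{lem:trap}, the only curves which can meet $\R\times\zeta_l$ are the gradient cylinders below the $v_j$. So $\pi$ carries $A_{\zeta_l}$ to contraction with the functional whose value on $v_j$ is the intersection number of $\zeta_l$ with the arc descending from $v_j$. These arcs form a basis of the homology of $P_k^+$ relative to its lower boundary. By Poincar\'e duality the $2k$ functionals are independent, and we use them as coordinates on the span of the $v_j$.
\end{proof}

\section{Proof of the equivalence}

We prove the following statement. For $n=1$ and $D=2g$ it is the first part of Theorem~\ref{thm:main}.

\begin{Thm}\label{thm:links}
For every fibred link and every $a\in H_1(Y_0)$, the complexes $\cC(K_0,a)$ and $\cP(a)$ are filtered chain homotopy equivalent, by maps which preserve the relative $\Z/\delta(a)$-gradings.
\end{Thm}

We first show that the modules $\cM_k$ determine a filtered complex. We then construct a cap, and use it to identify the two modules in Proposition~\ref{prop:handles}.

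\subsection{Some algebra}\label{ss:algebra}
A finite dimensional filtered complex over $\F$, graded by a cyclic group, is a direct sum of \emph{elementary} complexes. This follows by Gaussian elimination on a homogeneous filtered basis, as in \cite{Ba}. An elementary complex is spanned either by a single cycle $x$, or by two elements $x,x'$ with $\partial x'=x$. In the second case it is filtered contractible if $x$ and $x'$ have the same level.

\begin{Lemma}\label{lem:algebra}
Let $\delta>0$, and let $\cB,\cB'$ be finite dimensional $\Z/\delta$-graded filtered complexes in which $F_{-1}=0$ and $F_D$ is the whole complex. Suppose that for every $k$ there is an isomorphism $\cM_k(\cB)\cong\cM_k(\cB')$ which is homogeneous of some degree and commutes with the $\zeta_l$. Then, after a shift of grading, $\cB$ and $\cB'$ are homotopy equivalent as graded filtered complexes.
\end{Lemma}

\begin{proof}
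Some degree occurs for infinitely many $k$. After a shift we may assume that it is zero. Put
\[
r^u_{i,j}(\cB)=\operatorname{rank}\big(H_u(F_i\cB)\to H_u(F_j\cB)\big),\qquad i\le j\le D .
\]
Let $2k\ge D$ and $r\geq0$. For $m+r\le D$, the $r$-fold contractions of elements of $\Lambda^{m+r}\F^{2k}$ span $\Lambda^m\F^{2k}$. Hence the images of all products of $r$ of the operators $\zeta_l$ span the subspace
\[
\bigoplus_m\Lambda^m\F^{2k}\otimes\operatorname{im}\big(H_*(F_{D-m-r}\cB)\to H_*(F_{D-m}\cB)\big)
\]
of $\cM_k(\cB)$. In degree $u$ this subspace has dimension
\[
\sum_{m=0}^D\binom{2k}{m}\,r^{u-m}_{D-m-r,\,D-m}(\cB).
\]
These numbers are the same for $\cB$ and $\cB'$ for infinitely many $k$. The $\binom{2k}{m}$ are polynomials in $k$ of distinct degrees, so $r^u_{i,j}(\cB)=r^u_{i,j}(\cB')$ for all $u,i,j$.

The difference $r^u_{i,j}-r^u_{i-1,j}$ counts the elementary summands in which $x$ has degree $u$ and level $i$, and $x'$ is absent or has level greater than $j$. Taking differences in $j$, we find that $\cB$ and $\cB'$ have the same summands, apart from filtered contractible ones.
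\end{proof}

\subsection{The cap}

\begin{Lemma}\label{lem:cap}
Fix an even integer $\delta>0$ and an even residue class modulo $\delta$. There are fibred knots $L\subset S^1\times S^2$ of arbitrarily large genus $g_L$, with $2g_L$ in that class, which have the following properties.
\begin{enumerate}
\item The $\Spinc$ structure $\mathfrak r$ of the open book satisfies $\langle c_1(\mathfrak r),[S^2]\rangle=\delta$.
\item On the exterior $X_L$, every class in $H^2(X_L;\R)$ contains a form as in Section~\ref{ss:pfh} with fibres of area one and no short orbits. Near the boundary its return map is a rotation, in the direction of the boundary orientation, by an angle in $(0,2\pi/D)$.
\item The reduced knot complex $\sC_L$ of $\overline L\subset\overline{S^1\times S^2}$ has exactly two generators of Alexander degree at most $D-g_L$. They are $\mathbf c$, of degree $-g_L$, and $\mathbf h$, of degree $1-g_L$. Both lie in $\mathfrak r$, and $\partial[\mathbf c,i,j]$ contains $[\mathbf h,i-1,j]$.
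\end{enumerate}
\end{Lemma}

\begin{proof}
By the theorems of Lutz--Martinet and Giroux, there is an open book of $S^1\times S^2$ which satisfies (1) and has connected binding $L_0$, say of genus $g_0$. Let $q>D$ be odd and put $p=2+\delta q$, so that $p$ and $q$ are coprime. Let $L$ be the $(p,q)$-cable of $L_0$, where $p$ is the longitudinal winding. Then $L$ is fibred and
\[
2g_L-1=p(2g_0-1)+q(p-1)\equiv2(2g_0-1)+q\pmod\delta .
\]
So $q$ can be chosen to make $g_L$ large with $2g_L$ in the given class. The plane fields of the two open books agree outside a neighbourhood of the null-homologous knot $L_0$. This proves (1).

The manifold $X_L$ is the union of the exterior of $L_0$ and a cable space. In the cable space the pages are transverse to the Seifert fibres. A regular fibre has degree $pq$, and the singular fibre has degree $q$. Choose an area-preserving monodromy flow which follows the Seifert fibres there. Near $\partial X_L$ its return map is the rotation by $2\pi/pq$. In the exterior of $L_0$ the return map cyclically permutes $p$ copies of the page of $L_0$, so all periods there are multiples of $p$. Hence there are no short orbits. This remains true after adding any of the forms of Remark~\ref{rmk:flux} supported in the exterior of $L_0$. These forms represent all of $H^2(X_L;\R)\cong H^2(S^1\times S^2;\R)$, which proves (2).

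For (3), take the exact form given by (2). Add a collar in which the rotation angle decreases to zero, and make the long orbits nondegenerate. In degrees at most $D$, the sharp complex of $L$ is then generated by the empty set and the hyperbolic boundary orbit. The isomorphism \eqref{eq:known} of \cite{CGHsut} gives the assertion about generators.

The monodromy of $L$ has fractional Dehn twist coefficient $1/pq>0$, so its inverse is not right-veering \cite{KR}. By \cite[Theorem 1.8]{BVV}, in the knot complex of the mirror of $\overline L$ a vertical arrow of length one ends at the bottom generator. By duality, in $\sC_L$ a vertical arrow of length one starts at the top generator. By the symmetry which exchanges $i$ and $j$, a horizontal arrow of length one starts at $\mathbf c$. It must end at $\mathbf h$. In particular $\mathbf h$ lies in the same $\Spinc$ structure as $\mathbf c$, which is $\mathfrak r$.
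\end{proof}

For the next two subsections fix $k$, a class $a\in H_1(Y_0)$, and an even integer $\delta>0$ dividing $\delta(a)$. Let $L$ be as in Lemma~\ref{lem:cap}, with
\[
G=g+k+g_L>D+1,\qquad 2G-2-2D\equiv0\pmod\delta .
\]
Let $M$ be the zero surgery on $K_k\#L$. It is obtained by gluing $X_k$ to $X_L$, meridian to meridian, and it fibres with a closed fibre $\Sigma$ of genus $G$. By the Mayer--Vietoris sequence, $H_1(X_k)$ injects into $H_1(M)$ and
\begin{equation}\label{eq:H2}
H_2(M)=\Z[\Sigma]\oplus H_2(X_k)\oplus H_2(X_L).
\end{equation}
Let $\Gamma\in H_1(X_k)$ be the class of degree $D$ with image $a$, and put $\s_\Gamma=\s_V+\PD(\Gamma)$. Then $\langle c_\Gamma,[\Sigma]\rangle=2-2G+2D$. On the exterior of $K_k\#L$, the structure $\s_\Gamma$ agrees with $\s_a\#\mathfrak r$. By \eqref{eq:H2}, the divisibility of $c_\Gamma$ is $\delta$.

\subsection{Capping in periodic Floer homology}
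Theorem~\ref{thm:closed} requires a monotone form, whereas $\omega$ is exact on $X_k$. We must also exclude curves which cross the cap. Both problems are solved by fixing the area of $\Sigma$ and letting its genus grow.

\begin{Prop}\label{prop:capP}
If $g_L$ is large enough, then $PFH_D(X_k,a)\cong HF^+(\overline M,\s_\Gamma)$. The isomorphism preserves relative gradings modulo $\delta$ and commutes with the $A_{\zeta_l}$.
\end{Prop}

\begin{proof}
\emph{Step 1: a monotone form.} By Remark~\ref{rmk:flux}, the class $-c_\Gamma|_{X_k}$ is represented by a closed form $\eta$ which vanishes on $V$ and is supported away from the short orbits and the boundary. For each of the finitely many pairs $\alpha,\alpha'$ of orbit sets in the class $\Gamma$, fix a relative class $Z_{\alpha\alpha'}$ in $X_k$. Choose $E>0$ such that
\begin{equation}\label{eq:E}
\int_{Z_{\alpha\alpha'}}(\omega+\rho\eta)+\rho\,\big(I(Z_{\alpha\alpha'})-1\big)\le E-1
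\end{equation}
for all $\alpha,\alpha'$ and all $\rho\in[0,1]$. Enlarge $X_k$ by a boundary neck $\cN$ of area greater than $E$. By Lemma~\ref{lem:neck} this does not change its complex. None of these choices depends on $L$.

Join $\cN$ to $X_L$ by a further neck of area one. This is possible by Lemma~\ref{lem:cap}(2), since the boundary of the page of $L$ is oriented by $-\vartheta$. The area of $\Sigma$ is now independent of $L$, so
\[
\rho=\frac{\operatorname{area}(\Sigma)}{2G-2-2D}
\]
tends to zero as $g_L$ grows. Assume that $\rho\le1$, and that $\rho$ is so small that $\omega+\rho\eta$ has the same short orbits as $\omega$.

Let $\omega_M$ be $\omega+\rho\eta$ on $X_k$, the neck form on the connecting neck, and on $X_L$ the form of Lemma~\ref{lem:cap}(2) in the class $-\rho\,c_\Gamma|_{X_L}$. By \eqref{eq:H2}, $[\omega_M]=-\rho\,c_\Gamma$. The short orbits of $\omega_M$ are those of $X_k$, so the two complexes have the same generators and the same grading modulo $\delta$.

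\emph{Step 2: no curve enters the cap.} Let $Z$ be a relative class in $M$ from $\alpha$ to $\alpha'$ with $I(Z)=1$. By \eqref{eq:amb} and monotonicity, $\int_Z\omega_M$ equals the left side of \eqref{eq:E}.

Choose an almost complex structure $J_M$ for $\omega_M$ as in Section~\ref{ss:pfh}, equal to $J$ on $V|_{X_k}$. By Lemma~\ref{lem:neck}, no $J_M$-holomorphic curve of degree at most $D$ and energy at most $E$ meets the interior of $\cN$. Nor does such a curve have a component on the side of $\cN$ which contains $X_L$: that side has no short orbits, and closed curves are fibres, which cross $\cN$.

Now perturb $(\omega_M,J_M)$, keeping the class $[\omega_M]$, to a pair which satisfies the genericity hypotheses of Theorem~\ref{thm:closed}. If the perturbation is small enough, all currents with $I=1$ in the class $\Gamma$ have energy at most $E$. By Gromov compactness for currents \cite[Section 9]{Hu1} and the previous paragraph, they also lie in $\R\times X_k$ and avoid the outer half of $\cN$.

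\emph{Step 3: the counts agree.} Let $g_L$ tend to infinity, and let the size of the perturbation tend to zero. On $X_k$ the data then converge smoothly to $(\omega,J)$. Take a sequence of currents with $I=1$ for these data. They have energy at most $E$ and stay away from $\partial X_k$. By \cite[Lemma 9.8]{Hu1} we may assume that they lie in one relative class, and then the relative adjunction formula bounds their genus.

A subsequence therefore converges to a $J$-holomorphic building of total ECH index one. Since $J$ is regular, one level has $I=1$ and the others are branched covers of trivial cylinders. The partition conditions exclude the latter, exactly as in the proof that the differential is well defined \cite[Section 5.3]{Hu2}. So the limit is a $J$-holomorphic current with $I=1$.

There are finitely many such currents modulo translation, and they are regular. By the implicit function theorem, for large $g_L$ they are in bijection with the currents counted in $M$, and the bijection preserves relative classes. Hence $PFC(M,\Gamma)$ and $PFC_D(X_k,a)$ have the same differential and the same maps $A_{\zeta_l}$. Theorem~\ref{thm:closed} completes the proof.
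\end{proof}

\subsection{Capping in Heegaard Floer homology}

\begin{Prop}\label{prop:capH}
There is an isomorphism $HF^+(\overline M,\s_\Gamma)\cong H_*(F_D\,\cC(K_k,a))$ which preserves relative gradings modulo $\delta$ and commutes with the $A_{\zeta_l}$.
\end{Prop}

\begin{proof}
The class $c_1(\s_a\#\mathfrak r)$ is nonzero on an embedded sphere, so $HF^+$ vanishes in this $\Spinc$ structure. Apply Lemma~\ref{lem:zero} to $K_k\#L$ with $m=D-G+1$. With the K\"unneth formula, it identifies $HF^+(\overline M,\s_\Gamma)$ with the homology of
\[
\mathsf T=(\sC\otimes\sC_L)\{i\ge0,\ j\le D-G\},
\]
where $\sC$ is the knot complex of $\overline{K_k}$ in $\s_a$. The loops $\zeta_l$ act on the first factor.

Since $\sC_L$ is reduced and $\mathbf c$ is its bottom generator, every term of $\partial\mathbf c$ lowers $i$. Therefore $\mathbf x\mapsto\mathbf x\otimes\mathbf c$, with $i=0$, defines a chain map
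\[
f\colon F_D\,\cC(K_k,a)\longrightarrow\mathsf T .
\]
It is homogeneous and commutes with the $A_{\zeta_l}$. To prove that it is a quasi-isomorphism, we may take $\sC$ reduced. Its generators then have Alexander degree at least $-g-k$. By Lemma~\ref{lem:cap}(3), $\mathsf T$ is spanned by elements of the forms $[\mathbf x\otimes\mathbf c,i,j]$ and $[\mathbf x\otimes\mathbf h,i,j]$.

Give these elements the weights $i+j$ and $i+j+1$ respectively. No term of the differential raises the weight, and the terms which preserve it are exactly
\[
[\mathbf x\otimes\mathbf c,i,j]\longmapsto[\mathbf x\otimes\mathbf h,i-1,j],\qquad i\ge1 .
\]
They pair off all the generators outside the image of $f$. So $f$ is injective with acyclic cokernel.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:links}]
Let $\delta>0$ be an even integer dividing $\delta(a)$. For every $k$, Propositions~\ref{prop:handles}, \ref{prop:capP} and \ref{prop:capH} give
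\[
\cM_k(\cP(a))\cong PFH_D(X_k,a)\cong H_*(F_D\,\cC(K_k,a))\cong\cM_k(\cC(K_0,a)).
\]
These isomorphisms preserve relative gradings modulo $\delta$ and the actions of the $\zeta_l$. Take $\cC(K_0,a)$ reduced. Since $D\ge2g$, Lemma~\ref{lem:algebra} applies. If $\delta(a)>0$, the choice $\delta=\delta(a)$ proves the theorem.

If $\delta(a)=0$, choose $\delta$ so large that any two degrees occurring in the same complex differ by less than $\delta/2$. The resulting bijection between the non-contractible elementary summands preserves differences of degrees modulo $\delta$. It therefore preserves them in $\Z$.
\end{proof}

\section{Applications}\label{s:app}

In this section $K$ is a knot, and $\cC$ is the sum of the complexes $\cC(K,a)$ over all $a$.

\begin{proof}[Proof of Corollary~\ref{cor:minus}]
The integer $D$ may be taken as large as we wish. For $d\le D$, Theorem~\ref{thm:links} identifies $PFH_d(T_\vf)$ with $H_*(F_d\,\cC)$, and multiplication by $e$ with the map induced by inclusion. On the other hand
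\[
HFK^-(\overline Y,\overline K;m)=H_*(\sC\{i\le0,\ j=m\}).
\]
Exchanging $i$ and $j$ and then translating identifies this group with $H_*(\sC\{i=0,j\le-m\})=H_*(F_{g-m}\,\cC)$, and it identifies $U$ with the map induced by inclusion. This proves the first assertion.

By definition, $b$ is the least $d$ for which the generator of $H_*(F_0\,\cC)$ vanishes in $H_*(F_d\,\cC)$, and it is infinite if there is no such $d$. This generator corresponds to the empty orbit set, whose image in degree $d$ is $e^d$. Finally, if $Y=S^3$, the least $d$ for which $H_*(F_d\,\cC)\to H_*(\cC)$ is nonzero is $g$ plus the $\tau$ invariant of the mirror of $K$. This is $g-\tau(K)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Phi}]
Take $D=2g$, and data for which $\Phi$ is defined. The source of $\Phi$ is a filtered model for $\cC$ \cite[Section 2.3]{GS}. The map $\Phi$ is a quasi-isomorphism \cite{CGHeq} and is filtered \cite[Theorem 3.5]{GS}. So $\Phi_*$ embeds the image of $H_*(F_d\,\cC)$ in $H_*(\cC)$ into the image of $H_*(F_d\cP)$ in $H_*(\cP)$. By Theorem~\ref{thm:main} these images have the same dimension. Hence $\Phi_*$ identifies them.

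By Section~\ref{ss:algebra}, each of the two filtered complexes is the direct sum of its homology, with the induced filtration, and an acyclic complex. By Theorem~\ref{thm:main} the two acyclic complexes are filtered homotopy equivalent. The sum of such an equivalence with $\Phi_*$ is a filtered homotopy equivalence which induces $\Phi_*$ on homology. Over a field, two chain maps which agree on homology are chain homotopic.
\end{proof}

We finish with the Maslov grading of a fixed point in the group studied in \cite{GS}.

\begin{Prop}\label{prop:maslov}
Suppose that $Y$ is an integer homology sphere, and let $m_0$ be the Maslov grading of $\widehat{HFK}(\overline Y,\overline K;-g)$. Give an orbit $\gamma$ of period one the degree
\[
m_0+\CZ(\gamma)-\slk(\gamma),
\]
where $\CZ$ is computed in the Seifert framing. Then $\widehat{HFK}(\overline Y,\overline K;1-g)\cong HF^\sharp(\vf)$ as $\Z$-graded vector spaces.
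\end{Prop}

\begin{proof}
The equivalence of Theorem~\ref{thm:main} matches the bottom filtration levels, so $e^{2g}$ has degree $m_0$. By \eqref{eq:add}, the degree of $\gamma e^{2g-1}$ is $m_0+I(Z)$, where $Z$ is the unique relative class in $X$ from $\gamma$ to $e$.

We compute $I(Z)$ in the Seifert framings. The orbit $e$ bounds a meridian disc of $K$. Thus its Seifert framing is the product framing, $\slk(e)=-1$, and $e$ does not link $\gamma$. It follows that the relative self-intersection number of $Z$ is zero, and that its relative Chern number is $-\slk(\gamma)+\slk(e)$. Since $\CZ(e)=-1$,
\[
I(Z)=\big(-\slk(\gamma)-1\big)+\CZ(\gamma)+1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:alt}]
The pseudo-Anosov map can be made smooth and area-preserving by changing it only near its singular points and the boundary. Each nonsingular interior fixed point is then alone in its Nielsen class; see \cite[Sections 3 and 4]{CC} and \cite[Section 5]{GS}. This remains true after we attach the standard collar and make a small perturbation. The flux condition holds because $H^2(X)=0$.

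The differential of fixed point Floer homology preserves Nielsen classes, so $\gamma$ represents a nonzero class in $HF^\sharp(\vf)$. For an alternating knot, the Maslov and Alexander gradings on $\widehat{HFK}$ differ by a constant \cite{OSalt}. Hence the group in Alexander degree $1-g$ lies in Maslov grading $m_0+1$, and Proposition~\ref{prop:maslov} gives the formula.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} A. Alfieri and C. C. Tsang, \emph{Heegaard Floer theory and pseudo-Anosov flows I, II}, preprints (2025).

\bibitem{BHS} J. A. Baldwin, Y. Hu and S. Sivek, \emph{Khovanov homology and the cinquefoil}, J. Eur. Math. Soc. 27 (2025).

\bibitem{BNS} J. A. Baldwin, Y. Ni and S. Sivek, \emph{Floer homology and right-veering monodromy}, arXiv:2204.04093.

\bibitem{BVV} J. A. Baldwin and D. S. Vela-Vick, \emph{A note on the knot Floer homology of fibered knots}, Algebr. Geom. Topol. 18 (2018); arXiv:1801.06563.

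\bibitem{Ba} S. Barannikov, \emph{The framed Morse complex and its invariants}, Adv. Soviet Math. 21 (1994).

\bibitem{Br} T. A. G. Brown, \emph{Embedded contact knot homology and a surgery formula}, arXiv:1902.03688.

\bibitem{CGHob} V. Colin, P. Ghiggini and K. Honda, \emph{Embedded contact homology and open book decompositions}, arXiv:1008.2734.

\bibitem{CGHeq} V. Colin, P. Ghiggini and K. Honda, \emph{The equivalence of Heegaard Floer homology and embedded contact homology via open book decompositions I, II}, Publ. Math. Inst. Hautes \'Etudes Sci. 139 (2024).

\bibitem{CGHsut} V. Colin, P. Ghiggini and K. Honda, \emph{Sutured Heegaard Floer and embedded contact homologies are isomorphic}, arXiv:2403.16492.

\bibitem{CC} A. Cotton-Clay, \emph{Symplectic Floer homology of area-preserving surface diffeomorphisms}, Geom. Topol. 13 (2009).

\bibitem{GS} P. Ghiggini and G. Spano, \emph{Knot Floer homology of fibred knots and Floer homology of surface diffeomorphisms}, arXiv:2201.12411.

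\bibitem{HWZ} H. Hofer, K. Wysocki and E. Zehnder, \emph{Properties of pseudo-holomorphic curves in symplectisations II}, Geom. Funct. Anal. 5 (1995).

\bibitem{Hu1} M. Hutchings, \emph{An index inequality for embedded pseudoholomorphic curves in symplectizations}, J. Eur. Math. Soc. 4 (2002).

\bibitem{Hu2} M. Hutchings, \emph{Lecture notes on embedded contact homology}, in Contact and symplectic topology, Bolyai Soc. Math. Stud. 26 (2014).

\bibitem{HS} M. Hutchings and M. Sullivan, \emph{The periodic Floer homology of a Dehn twist}, Algebr. Geom. Topol. 5 (2005).

\bibitem{KR} W. Kazez and R. Roberts, \emph{Fractional Dehn twists in knot theory and contact topology}, Algebr. Geom. Topol. 13 (2013).

\bibitem{KM} P. Kronheimer and T. Mrowka, \emph{Monopoles and three-manifolds}, Cambridge University Press, 2007.

\bibitem{KLT} \c{C}. Kutluhan, Y.-J. Lee and C. H. Taubes, \emph{HF${}={}$HM, I--V}, Geom. Topol. 24 (2020).

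\bibitem{LT} Y.-J. Lee and C. H. Taubes, \emph{Periodic Floer homology and Seiberg--Witten--Floer cohomology}, J. Symplectic Geom. 10 (2012).

\bibitem{Ni} Y. Ni, \emph{Knot Floer homology and fixed points}, arXiv:2201.10546.

\bibitem{OSalt} P. Ozsv\'ath and Z. Szab\'o, \emph{Heegaard Floer homology and alternating knots}, Geom. Topol. 7 (2003).

\bibitem{OSprop} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic disks and three-manifold invariants: properties and applications}, Ann. of Math. 159 (2004).

\bibitem{OSknot} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic disks and knot invariants}, Adv. Math. 186 (2004).

\bibitem{OScontact} P. Ozsv\'ath and Z. Szab\'o, \emph{Heegaard Floer homology and contact structures}, Duke Math. J. 129 (2005).

\bibitem{OStri} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic triangles and invariants for smooth four-manifolds}, Adv. Math. 202 (2006).

\bibitem{OSint} P. Ozsv\'ath and Z. Szab\'o, \emph{Knot Floer homology and integer surgeries}, Algebr. Geom. Topol. 8 (2008).

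\bibitem{Ra} J. Rasmussen, \emph{Floer homology and knot complements}, Ph.D. thesis, Harvard University, 2003.

\bibitem{Si} R. Siefring, \emph{Relative asymptotic behavior of pseudoholomorphic half-cylinders}, Comm. Pure Appl. Math. 61 (2008).

\bibitem{Sp} G. Spano, \emph{A categorification of the Alexander polynomial in embedded contact homology}, Algebr. Geom. Topol. 17 (2017); arXiv:1410.5081.

\bibitem{We} C. Wendl, \emph{Automatic transversality and orbifolds of punctured holomorphic curves in dimension four}, Comment. Math. Helv. 85 (2010).

\end{thebibliography}

\end{document}
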